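# Linear-Time Convex Approximation: Intersection Queries, Minkowski Sums, Width and Kernels

Claude

*Autonomous unpublished manuscript*

## Abstract

Fix $d\ge2$ and put $N=\varepsilon^{-(d-1)/2}$. Arya, da Fonseca and Mount showed how to preprocess polytopes of size $n$ in $\mathbb R^d$ independently, in $O(n\log\frac1\varepsilon+N\varepsilon^{-\alpha})$ time for any fixed $\alpha>0$, so that $\varepsilon$-approximate intersection queries take polylogarithmic time. They approximated Minkowski sums and the width within the same construction time. We reduce all three construction times to $O(n+N)$ in expectation, and the query time to $O(\log\frac1\varepsilon)$, with $O(N)$ space. We also compute $\varepsilon$-kernels of size $O(N)$ in linear expected time, and answer approximate membership and directional width queries in constant time with $O(N)$ space. Deterministic constructions lose at most a factor $O(\log\log\frac1\varepsilon)$.

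## 1. Introduction

Polytopes are full-dimensional and are given by $n$ points or by $n$ halfspaces. Hidden constants depend only on $d$, and $0<\varepsilon\le1/4$. For a convex body $K$, put
$$h_K(u)=\max_{p\in K}u\cdot p,\qquad w_K(u)=h_K(u)+h_K(-u).$$
As in [1], let $K_\varepsilon=K\oplus\frac\varepsilon2(K\oplus-K)$. Its support function is $h_K+\frac\varepsilon2w_K$. We use the following notions.

- An *$\varepsilon$-approximation* of $K$ is a set between $K$ and $K_\varepsilon$.
- An *intersection query* must answer yes if $A\cap B\ne\emptyset$, and no if $A_\varepsilon\cap B_\varepsilon=\emptyset$.
- A *membership query* must answer yes if $q\in K$, and no if $q\notin K_\varepsilon$.
- An *$\varepsilon$-extreme query* for $u$ returns $p\in K$ with $u\cdot p\ge h_K(u)-\varepsilon w_K(u)$. Two such queries approximate a directional width.
- An *$\varepsilon$-kernel* [7] of a point set $S$ is a subset $S'$ with $w_{S'}\ge(1-\varepsilon)w_S$.

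### Previous results

The table lists the best bounds I know for general fixed $d$. All its data structures use $O(N)$ space.

| Problem | Previous bound | This paper |
|---|---|---|
| Intersection, preprocessing | $O(n\log\frac1\varepsilon+N\varepsilon^{-\alpha})$ [1] | $O(n+N)$ expected |
| Intersection, query | $O(\log^{d+1}\frac1\varepsilon)$, from the proof in [1] | $O(\log\frac1\varepsilon)$ |
| Minkowski sum, width | $O(n\log\frac1\varepsilon+N\varepsilon^{-\alpha})$ [1] | $O(n+N)$ expected |
| Kernel, diameter | $O(n\log\frac1\varepsilon+N\varepsilon^{-\alpha})$ [2] | $O(n+N)$ expected |
| Directional width query | $O(\log^2\frac1\varepsilon)$ [2] | $O(1)$ |
| Membership query | $O(\log\frac1\varepsilon)$ [2, 3, 5] | $O(1)$ |

Independently of [2], Chan [10] constructed kernels in time within a factor of about $\varepsilon^{-3/2}$ of $O(n+N)$. The lack of a linear-time construction is noted in [2]. For $d\le3$, logarithmic intersection queries already follow from the exact structures of Barba and Langerman [8].

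### New results

We use the real RAM with square roots and the floor function. Floors serve only to find the cell containing a point in a regular grid with $\varepsilon^{-O(1)}$ cells, as in the usual grid-rounding algorithms [7, 9]. Our randomized algorithms are always correct. Space and query bounds are worst-case.

**Theorem 1.** A polytope can be preprocessed in $O(n+N)$ expected time into a structure of size $O(N)$. For any two independently preprocessed polytopes, an intersection query on any nonsingular affine images of them takes $O(\log\frac1\varepsilon)$ time.

**Theorem 2.** Each of the following can be computed in $O(n+N)$ expected time:

- (a) an $\varepsilon$-approximation of the Minkowski sum of two polytopes, given by $O(N)$ points or by $O(N)$ halfspaces, as desired;
- (b) a slab containing $n$ given points whose width is at most $1+\varepsilon$ times the minimum;
- (c) an $\varepsilon$-kernel of size $O(N)$ of $n$ given points, and a pair of them at distance at least $1-\varepsilon$ times the diameter.

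**Theorem 3.** A polytope can be preprocessed in $O(n+N)$ expected time into a structure of size $O(N)$ that answers $\varepsilon$-extreme queries and membership queries in $O(1)$ time.

The improvement does not rest only on randomization or on floors:

- Deterministically, every construction above takes $O((n+N)\log\log\frac1\varepsilon)$ time. For point input, those of Theorems 1 and 2 take $O(n\log\log\frac1\varepsilon+N)$ time.
- Without floors, binary search in the grids gives expected construction time $O((n+N)\log\frac1\varepsilon)$ and intersection query time $O(\log^2\frac1\varepsilon)$.

Both terms in Theorem 2(a) are necessary in the worst case, because the input must be read and an approximation of a ball has size $\Omega(N)$. The kernel bound is in fact $O(n)$, since for $n\le N$ one can return the input. I do not claim optimality of the intersection query time, or of the term $N$ for the width.

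### Method

We cover the domain of a convex function by boxes on which it is nearly affine. The boxes are analogues of the Macbeath regions used in [2, 3, 5]. A second-moment inequality (Lemma 5) bounds the sum of their *reciprocal* volumes. It is a functional relative of the volume-sensitive bound of Arya, Arya, da Fonseca and Mount [4]. We use it in two ways.

First, each cell of a uniform grid can afford space quadratic in its number of boxes, much as in perfect hashing [12]. This pays for search trees of constant depth (Section 3).

Second, it bounds the cost of moving input data from the boxes of the conjugate function to those of the function itself. This lets us increase the accuracy of an approximation in linear time (Section 4).

A sampling recursion in the style of [11, 14] then avoids processing the whole input at every accuracy (Section 5). Section 6 derives the geometric results.

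## 2. Local norms

Put $k=d-1$. In Sections 2 and 3, $M$ is a positive integer, and $f:\mathbb R^k\to\mathbb R$ is convex and $M$-Lipschitz for the $\ell_1$ norm. The Euclidean norm is written $|\cdot|$. For $t\ge0$, the *$t$-subdifferential* is
$$\partial_tf(x)=\{g: f(y)\ge f(x)+g\cdot(y-x)-t\text{ for all }y\}.$$
It is a nonempty compact convex subset of $[-M,M]^k$. For $t>0$ define the norm
$$\|v\|_{x,t}=|v|+\frac1t\max_{g,g'\in\partial_tf(x)}(g-g')\cdot v .$$

**Lemma 4.** Let $0<t\le s$, $g_0\in\partial_0f(x)$, $y=x+v$ and $\theta=\|v\|_{x,t}$.

- (a) $\|\cdot\|_{x,s}\le\|\cdot\|_{x,t}\le\frac st\|\cdot\|_{x,s}$.
- (b) If $\theta\le1$, then $0\le f(y)-f(x)-g_0\cdot v\le\theta t$.
- (c) If $\theta\le\frac12$, then $\partial_sf(y)\subseteq\partial_{2s}f(x)$, and the norms $\|\cdot\|_{x,t}$ and $\|\cdot\|_{y,t}$ are within a factor $2$ of each other.
- (d) $\partial_tf(x)$ is continuous in $x$ for the Hausdorff metric.

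*Proof.* Let $\gamma_x(g)=\sup_z\,[f(x)+g\cdot(z-x)-f(z)]$. This is a nonnegative convex function of $g$, it vanishes at $g_0$, and $\partial_tf(x)=\{\gamma_x\le t\}$. Hence
$$\partial_tf(x)\subseteq\partial_sf(x)\subseteq g_0+\tfrac st(\partial_tf(x)-g_0).\tag{1}$$
This proves (a). It also gives, whenever $\gamma_x(g)$ is finite,
$$|(g-g_0)\cdot v|\le\theta\max\{t,\gamma_x(g)\}.\tag{2}$$
Put $\Delta=f(y)-f(x)-g_0\cdot v\ge0$. From the definition,
$$\gamma_y(g)=\gamma_x(g)+\Delta-(g-g_0)\cdot v.\tag{3}$$
Take $g\in\partial_0f(y)$. For $\theta\le1$, (2) and (3) give $\Delta\le\theta\max\{t,\gamma_x(g)\}-\gamma_x(g)\le\theta t$. This is (b).

For $\theta<1$, (2), (3) and (b) give
$$\partial_tf(x)\subseteq\partial_{(1+2\theta)t}f(y),\qquad \partial_sf(y)\subseteq\partial_{s/(1-\theta)}f(x).$$
Together with (1), applied at $x$ and at $y$, these inclusions prove (c). Letting $\theta\to0$ proves (d). ∎

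Let $V(x)$ be the volume of the unit ball of $\|\cdot\|_{x,1}$.

**Lemma 5.** For $\Omega=[-M-1,M+1]^k$, we have $\displaystyle\int_\Omega V(x)^{-2}\,dx=O(M^k)$.

*Proof.* Let $\mathbb B$ be the Euclidean unit ball, and put
$$D(x)=x+\partial_1f(x)+\tfrac12\mathbb B,\qquad C(x)=D(x)-D(x).$$
The support function of the symmetric body $C(x)$ is $\|\cdot\|_{x,1}$. So $C(x)$ is the polar of the unit ball of that norm, and John's theorem gives $\operatorname{vol}C(x)=\Theta(1/V(x))$.

For $g\in\partial_1f(x)$ and $g'\in\partial_1f(y)$, adding the defining inequalities gives $(g-g')\cdot(y-x)\le2$. Therefore, for $z\in D(x)$ and $z'\in D(y)$,
$$(z-z')\cdot(y-x)\le2+|y-x|-|y-x|^2\le3.\tag{4}$$

Let $c(x)$ be the centroid of $D(x)$. A convex body $D\subset\mathbb R^k$ with centroid $c$ satisfies $c-D\subseteq k(D-c)$ (see [17]). Hence $c(x)+\frac1{k+1}C(x)\subseteq D(x)$. Put $\kappa=\frac1{2(k+1)}$ and $G(x)=c(x)+\kappa C(x)$. Then
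$$G(x)+\kappa C(x)\subseteq D(x).$$
If $z\in G(x)\cap G(y)$, apply (4) to the points of $z+\kappa C(x)\subseteq D(x)$ and to $z\in D(y)$. This gives $\|y-x\|_{x,1}\le3/\kappa$.

Thus the set $Y(z)=\{x\in\Omega:z\in G(x)\}$ has volume $O(V(x))$ for *every* $x\in Y(z)$. It follows that $\int_{Y(z)}V(x)^{-1}dx=O(1)$. Also, $Y(z)$ is empty unless $|z|_\infty\le2M+2$. Lemma 4(d) ensures measurability, so Fubini's theorem gives
$$\int_\Omega\frac{\operatorname{vol}G(x)}{V(x)}\,dx=\int\!\!\int_{Y(z)}\frac{dx}{V(x)}\,dz=O(M^k).$$
Since $\operatorname{vol}G(x)=\Theta(1/V(x))$, the lemma follows. ∎

## 3. A cover with constant-time point location

Divide $X=[-M,M]^k$ into $(2M)^k$ closed unit *grid cubes*. For a grid cube $Q$, let $jQ$ be the concentric cube of side $j$. A *box* is any parallelepiped. Two boxes $P,G$ are *matched* if
$$|(x-x')\cdot(g-g')|\le4k\qquad\text{for all }x,x'\in P,\ g,g'\in G.$$
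This relation is symmetric, and any two grid cubes are matched.

**Proposition 6.** Suppose that a function $\tilde f$ with $|\tilde f-f|\le1$ can be evaluated in time $T\ge1$. In $O(TM^k)$ deterministic time we can build a structure of size $O(M^k)$, called an *atlas* of $f$. It has $O(M^k)$ boxes $P$. Each is owned by a grid cube and has a matched *partner* box $P^*$. Moreover:

1. $\partial_3f(y)\subseteq P^*$ for all $y\in P$.
2. There are $O(M^k)$ pairs $(P,Q')$ in which $Q'$ is a grid cube meeting $P^*$, and the atlas lists them.
3. Given $x\in X$, we find in $O(1)$ time a grid cube $Q\ni x$ and a box $P\ni x$ owned by $Q$.

*Proof.* We build a search tree for each grid cube. The leaves are the boxes of the atlas.

**Step 1: the deviation from an affine function.** For $Q$ with center $c$, let
$$\delta_Q=\sum_{i=1}^k\big[f(c+2ke_i)+f(c-2ke_i)-2f(c)\big].$$
Using $\tilde f$, compute $\lambda_Q$ with $\delta_Q+2\le\lambda_Q\le\delta_Q+8k+2$. Along a row of cubes in direction $e_i$, the $i$th summands telescope to $O(1)$ differences of the form $f(z+2ke_i)-f(z)$, each of size $O(M)$. There are $O(M^{k-1})$ rows, so
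$$\sum_Q\lambda_Q=O(M^k).\tag{5}$$

Let $\ell$ be an affine function supporting $f$ at $c$. The convex function $f-\ell$ is nonnegative, and is at most $\lambda_Q$ at the points $c\pm2ke_i$. Their convex hull contains $3Q$, so $0\le f-\ell\le\lambda_Q$ on $3Q$.

Let $x\in2Q$, $t\ge\lambda_Q$ and $g\in\partial_tf(x)$. For $|v|=\frac12$ we get $(g-\nabla\ell)\cdot v\le2t$. Hence $|g-\nabla\ell|\le4t$, and
$$|v|\le\|v\|_{x,t}\le9|v|\qquad(x\in2Q,\ t\ge\lambda_Q,\ v\in\mathbb R^k).\tag{6}$$

Fix the constants $H=4k$, $\rho=\frac1{4(H+1)}$ and $\Lambda=26k$. For the cube $Q$, let $\beta$ be the least power of two with $\beta^H\ge\lambda_Q$. Put $t_i=\beta^{H-i}$ for $0\le i\le H$.

**Step 2: approximating the norms.** A *frame* at $(x,t)$ is a matrix $E$ with
$$\Lambda^{-1}|\xi|_\infty\le\|E\xi\|_{x,t}\le|\xi|_\infty\qquad\text{for all }\xi.$$
Suppose that $t\ge1$, and that we know a matrix $E'$ with $\Lambda^{-1}|\xi|_\infty\le\|E'\xi\|_{x,t}\le\Lambda|\xi|_\infty$. We find a frame in $O(T)$ time as follows.

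Test the $O(1)$ vectors $v=E'\xi$ with $\xi\in\frac1{2\Lambda}\mathbb Z^k\cap[-\Lambda,\Lambda]^k$. Accept $v$ if
$$|v|\le1\quad\text{and}\quad\tilde f(x+v)+\tilde f(x-v)-2\tilde f(x)\le6t.$$
Let $U$ be the unit ball of $\|\cdot\|_{x,t}$. By Lemma 4(b), every tested vector in $U$ is accepted. Conversely, if $v$ is accepted and $g,g'\in\partial_tf(x)$, then
$$(g-g')\cdot v\le f(x+v)+f(x-v)-2f(x)+2t\le12t.$$
So every accepted vector lies in $13U$.

Each point of $\frac12U$ lies in a cell of the lattice $\frac1{2\Lambda}E'\mathbb Z^k$ whose vertices are in $U$. These vertices are tested and accepted. Hence the convex hull of the accepted vectors contains $\frac12U$.

Choose $k$ accepted vectors forming a matrix $F$ of largest absolute determinant. By Cramer's rule, all accepted vectors lie in $F[-1,1]^k$. Thus $\frac12|\xi|_\infty\le\|F\xi\|_{x,t}\le13k|\xi|_\infty$, and $F/(13k)$ is a frame.

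For $x\in2Q$, (6) shows that the identity can serve as $E'$ at $t_0$. A frame at $(x,2t)$ can serve as $E'$ at $(x,t)$. By repeated halving, we obtain a frame at any $(x,t_i)$ in $O(T\log\lambda_Q)$ time.

**Step 3: the tree.** The root has level $-1$ and box $Q$. A node of level $i\in\{0,\dots,H\}$ has a center $x$, a frame $E$ at $(x,t_i)$, and the box $x+\rho E[-1,1]^k$. In the norm $\|\cdot\|_{x,t_i}$, this box lies between the balls of radii $\rho/\Lambda$ and $\rho$ about $x$.

Let $P$ be the box of a node of level $i-1<H$. For every $x\in P$, the diameter of $P$ in $\|\cdot\|_{x,t_i}$ is at most $9k\beta$. For the root this follows from (6). For other nodes, Lemma 4(a) and (c) give the bound $4\rho\beta$.

Divide $P$ into a regular grid of $\lceil18k\Lambda\beta/\rho\rceil^k=O(\beta^k)$ cells. Each cell has diameter at most $\rho/(2\Lambda)$ in all these norms. Scan the cells. Whenever a cell is not contained in the box of an existing child, create a child centered at the center of that cell. The new box contains the cell. In a table, record for each cell a child whose box contains it.

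A child centered at $x'$ is created only if its cell lies in no earlier child's box. So for each earlier sibling, centered at $x$,
$$\|x'-x\|_{x,t_i}>\rho/(2\Lambda).\tag{7}$$
Each center lies in its parent's box, and each non-root box has Euclidean radius at most $\rho$. Since $(H+1)\rho=\frac14$, all boxes lie in $2Q$.

To locate a point, find its grid cube and perform $H+1$ table lookups. This proves property 3.

**Step 4: each point lies in $O(1)$ leaf boxes.** Let $y$ lie in a leaf box. Let $x_0,\dots,x_H$ be the centers on the path to that leaf, and put $x_{H+1}=y$. We claim that
$$\|x_j-x_i\|_{x_i,t_i}\le2(j-i)\rho\le\tfrac12\qquad(0\le i\le H,\ i\le j\le H+1).$$
This follows by induction on $j$. If it holds for $j\le H$, Lemma 4 gives
$$\|x_{j+1}-x_j\|_{x_i,t_i}\le2\|x_{j+1}-x_j\|_{x_j,t_i}\le2\|x_{j+1}-x_j\|_{x_j,t_j}\le2\rho.$$

Call a node of level $i$ with center $x$ *near* $y$ if $\|y-x\|_{x,t_i}\le\frac12$. We have shown that every non-root node on the path is near $y$.

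Consider the children of one node that are near $y$. By Lemma 4(c) and (7), in the norm $\|\cdot\|_{y,t_i}$ their centers are within distance $1$ of $y$ and are pairwise more than $\rho/(4\Lambda)$ apart. By packing, there are $O(1)$ of them. The depth is constant, so $O(1)$ leaf boxes of each tree contain $y$. Finally, $y$ lies in $2Q$ for only $O(1)$ cubes $Q$.

**Step 5: size and time.** For a leaf box $P$ and $y\in P$, Lemma 4(c) gives $V(y)=\Theta(\operatorname{vol}P)$. Step 4 and Lemma 5 now yield
$$\sum_P\frac1{\operatorname{vol}P}=O\Big(\sum_P\int_PV(y)^{-2}dy\Big)=O(M^k).\tag{8}$$
Let $m_Q$ be the number of leaves owned by $Q$. By Step 4 their total volume is $O(1)$. The Cauchy–Schwarz inequality therefore bounds $m_Q^2$ by a constant times the sum of their reciprocal volumes. Hence
$$\sum_Qm_Q^2=O(M^k).\tag{9}$$

Processing an internal node takes $O(\beta^{2k})$ containment tests and $O(\beta^k)$ frame computations. Since $\beta\le2\lambda_Q^{1/(4k)}$, this costs $O(T\sqrt{\lambda_Q})$ time and $O(\sqrt{\lambda_Q})$ space. The tree of $Q$ has $O(m_Q)$ nodes, and
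$$m_Q\sqrt{\lambda_Q}\le m_Q^2+\lambda_Q.$$
By (5) and (9), the total time is $O(TM^k)$ and the total space is $O(M^k)$.

**Step 6: partners.** Let $P=x+\rho E[-1,1]^k$ be a leaf box, and let $v_1,\dots,v_k$ be the columns of $E$. Define $\sigma$ by $\sigma\cdot v_i=\tilde f(x+v_i)-\tilde f(x)$, and put
$$P^*=\{g:|(g-\sigma)\cdot v_i|\le1/\rho\ \text{ for all }i\}.$$
Then $P$ and $P^*$ are matched, and $\operatorname{vol}P\cdot\operatorname{vol}P^*=4^k$.

Let $g_0\in\partial_0f(x)$. Lemma 4(b) gives $|(\sigma-g_0)\cdot v_i|\le3$. If $y\in P$ and $g\in\partial_3f(y)$, then $g\in\partial_6f(x)$ by Lemma 4(c), so $|(g-g_0)\cdot v_i|\le6$ by (2). As $9\le1/\rho$, property 1 follows.

Since $|v_i|\le1$, the box $P^*$ contains $\sigma+\mathbb B$. The grid cubes meeting $P^*$ thus lie in its $(1+\sqrt k)$-fold dilation about $\sigma$, so there are $O(1/\operatorname{vol}P)$ of them. To list them, find a point of the convex set $P^*\cap X$, if there is one, and search through adjacent cubes using a reusable array of marks. This takes constant time per cube. Property 2 now follows from (8). ∎

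Let $W$ be the set of all vertices of the polytopes $P\cap X$, over the boxes $P$ of the atlas. It has size $O(M^k)$.

**Corollary 7.** Every $x\in X$ is a convex combination $\sum_i\mu_iz_i$ of points $z_i\in W$ such that:

- (a) $\sum_i\mu_if(z_i)\le f(x)+4k$;
- (b) if an affine function $\ell\le f$ has $\ell(z_i)\ge f(z_i)-1$ for some $i$, then $\ell(x)\ge f(x)-4k-1$.

*Proof.* Use the vertices of $P\cap X$ for a box $P\ni x$. Take $g\in\partial_0f(x)$ and $g_i\in\partial_0f(z_i)$. These lie in $P^*$, so
$$f(z_i)-f(x)\le g_i\cdot(z_i-x)\le g\cdot(z_i-x)+4k.$$
Averaging gives (a). In (b), $\nabla\ell\in\partial_1f(z_i)\subseteq P^*$. Hence $f(x)-f(z_i)\le g\cdot(x-z_i)\le\ell(x)-\ell(z_i)+4k$. ∎

## 4. Increasing the accuracy in linear time

Let $I=[-1,1]^k$. Let $\mathcal F$ be the class of convex functions on $I$ that are $1$-Lipschitz for the $\ell_1$ norm. We always extend $f\in\mathcal F$ to $\mathbb R^k$ by
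$$f(x)=\min_{y\in I}\big(f(y)+|x-y|_1\big)=f(\pi x)+|x-\pi x|_1,$$
where $\pi$ clamps each coordinate to $[-1,1]$. The extension is convex and $1$-Lipschitz for $\ell_1$. An affine function with slope in $I$ that is at most $f$ on $I$ is at most $f$ everywhere.

Define the *conjugate* $f^c\in\mathcal F$ by
$$f^c(g)=\max_{x\in I}\,(x\cdot g-f(x))\qquad(g\in I).$$
Since $f$ has a subgradient in $I$ at each point, $f^{cc}=f$. Conjugation does not increase uniform distances.

An *$M$-oracle* for $f$ evaluates it on $I$, and hence everywhere, with error at most $M^{-2}$. Multiplying arguments and slopes by $M$, and values by $M^2$, preserves conjugacy and puts us in the setting of Section 3. We call this *working at scale $M$*.

A *list* $L$ is a nonempty finite family of affine functions with slopes in $I$. Its upper envelope on $I$ is denoted by $f_L\in\mathcal F$.

**Proposition 8.** Suppose we have $M$-oracles with query time $T$ for $f\in\mathcal F$ and for $f^c$. Let $L$ be a list of size $n$ with $|f_L-f|\le M^{-2}$ on $I$, and let $0<\eta\le1$.

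In deterministic time $O(n+(T+\eta^{-k})M^k)$ we can build a structure of size $O(\eta^{-k}M^k)$ that stores a sublist $Z\subseteq L$. Given $x\in I$, it returns in $O(\eta^{-k})$ time some $\ell\in Z$ with
$$\ell(x)\ge f_L(x)-\eta M^{-2}.$$

*Proof.* Work at scale $M$, and build atlases of $f$ and $f^c$.

Call $\ell\in L$ *good at* $x\in X$ if $\ell(x)\ge f_L(x)-1$. If $a$ is the slope of such a function, then
$$a\in\partial_3f(x)\qquad\text{and}\qquad x\in\partial_3f^c(a).\tag{10}$$
The first inclusion holds because $\ell\le f+1$ everywhere and $\ell(x)\ge f(x)-2$. It implies $f^c(a)\le a\cdot x-f(x)+3$. The affine function $g\mapsto x\cdot g-f(x)$ is at most $f^c$ everywhere, and the second inclusion follows.

We use one operation three times. Let $P,G$ be matched boxes. To *thin a list with slope box $G$ for $P$*, discard the functions whose slopes are outside $G$. Divide $G$ into a regular grid of $J^k$ cells, where $J=\lceil12k/\eta\rceil$. From the functions with slopes in each cell, keep one that is largest at the center $z$ of $P$. This takes linear time plus $O(\eta^{-k})$.

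If $\ell$ has slope in $G$ and $\ell'$ is kept from the same cell, then
$$\ell(x)-\ell'(x)\le(\nabla\ell-\nabla\ell')\cdot(x-z)\le4k/J\le\eta/3\qquad(x\in P).\tag{11}$$

The construction has three stages.

1. Locate the slope of each $\ell\in L$ in the atlas of $f^c$. For each box $G$ of that atlas, thin the functions located there with slope box $G$ for $G^*$. Call the result $L_G$. Its slopes lie in the grid cube $Q'$ that owns $G$.
2. For each such $G$, and each grid cube $Q$ meeting $G^*$, send $L_G$ to the pair $(Q,Q')$. At each pair that receives something, thin the received functions with slope box $Q'$ for $Q$. Call the result $L_{Q,Q'}$.
3. For each box $P$ of the atlas of $f$, with owner $Q$, collect the lists $L_{Q,Q'}$ over all grid cubes $Q'$ meeting $P^*$. Thin their union with slope box $P^*$ for $P$. Call the result $L_P$.

By property 2 of the two atlases, there are $O(M^k)$ transmissions in stage 2 and $O(M^k)$ requests in stage 3. Each concerns $O(\eta^{-k})$ functions. A key $(Q,Q')$ consists of $2k$ integers from a range of size $2M$, so radix sorting groups the transmissions and requests in $O(M^k)$ time. This proves the time bound.

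We keep the atlas of $f$ and the lists $L_P$, whose union is $Z$. A query locates $x$ in a box $P$ with owner $Q\ni x$, and returns the function of $L_P$ that is largest at $x$.

For correctness, let $\ell_0$ attain $f_L(x)$. Suppose its slope was located in $G$, with owner $Q'$.

- By (10), $x\in G^*$. By (11), some $\ell_1\in L_G$ has $\ell_1(x)\ge f_L(x)-\eta/3$.
- The cube $Q$ meets $G^*$ at $x$, so $\ell_1$ was sent to $(Q,Q')$. Hence some $\ell_2\in L_{Q,Q'}$ has $\ell_2(x)\ge f_L(x)-2\eta/3$.
- The function $\ell_2$ is good at $x$, so by (10) its slope lies in $P^*\cap Q'$. It was therefore collected by $P$, and some $\ell_3\in L_P$ has $\ell_3(x)\ge f_L(x)-\eta$. ∎

**Proposition 9.** Let $L$ be a list of size $n$, and let $R\ge2$ be an integer. From $M$-oracles for $f_L$ and $f_L^c$ with query time $T$, we can build $RM$-oracles for both in deterministic time $O(n+(T+R^{3k})M^k)$. The new oracles have query time $O(R^{2k})$ and size $O(R^{2k}M^k)$, and they do not call the old ones.

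*Proof.* Put $f=f_L$ and $M_1=4kRM$. Proposition 8 with $\eta=(4kR)^{-2}$ gives an $M_1$-oracle $\tilde f$ for $f$.

Use it to build an atlas at scale $M_1$, in $O(R^{3k}M^k)$ time. Scale the vertex set $W$ back into $I$, and form the list
$$L'=\{g\mapsto z\cdot g-\tilde f(z):z\in W\},$$
of size $O(R^kM^k)$. Clearly $f_{L'}\le f^c+M_1^{-2}$. Corollary 7(a), applied at a maximizer in the definition of $f^c(g)$, gives $f_{L'}\ge f^c-(4k+1)M_1^{-2}$. Hence $|f_{L'}-f^c|\le\frac12(RM)^{-2}$.

Since $f^{cc}=f$, the old oracles allow us to apply Proposition 8 to $f^c$ and $L'$, with $\eta=1/(2R^2)$. The result is an $RM$-oracle for $f^c$. ∎

## 5. Building the oracles

**Proposition 10.** Let $L$ be a list of size $n$, and let $M$ be a power of two. We can build $M$-oracles for $f_L$ and $f_L^c$, with size $O(M^k)$ and query time $O(1)$, in expected time $O(n+M^k)$. We can also do so in deterministic time $O(n\log\log(4M)+M^k)$.

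*Proof.* For $M=1$, tabulate $f_L$ on a grid of spacing $1/(4k)$ in $I$, in $O(n)$ time. The value at the nearest grid point approximates $f_L$ within $1/8$. Maximizing $x\cdot g-f_L(x)$ over the grid approximates $f_L^c(g)$ within $1/4$.

**Deterministic construction.** Start from these $1$-oracles. Given $(M/2^j)$-oracles with $j\ge1$, apply Proposition 9 with $R=2^s$, where $s=\max\{1,\lfloor j/4\rfloor\}$. There are $O(\log\log(4M))$ rounds.

In the round with index $j$ we have $R^{3k}=O(2^{3jk/4})$. The preceding round used an exponent $s$ of at most $\max\{1,j/3\}$, so $T=O(2^{2jk/3})$. The round therefore costs $O(n+2^{-jk/4}M^k)$. Summing over the distinct values of $j$ gives the time bound. The last round has $R=2$, which gives the size and query bounds.

**Randomized construction.** Choose $C_0\ge1$ so that Proposition 8, at scale $m$ and with $\eta=1$, gives $|Z|\le C_0m^k$.

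If $M<4$ or $n<1000\,C_04^k$, start from the $1$-oracles and apply Proposition 9 repeatedly with $R=2$. This takes $O(n+M^k)$ time, because $M$ or $n$ is bounded.

Otherwise let $m\ge4$ be the largest power of two with $m\le M$ and $C_0m^k\le n/1000$. Put $\tau=m^{-2}$, and proceed as follows.

1. Draw a list $S$ of $\lfloor n/4\rfloor$ independent uniform samples from $L$. Recursively build $m$-oracles for $f_S$ and $f_S^c$.
2. By Proposition 8, find $Z\subseteq S$ with $|Z|\le n/1000$ and $f_Z\ge f_S-\tau$.
3. For each $\ell(x)=a\cdot x-b$ in $L$, use the conjugate oracle to estimate $\max_I(\ell-f_S)=f_S^c(a)-b$ within $\tau$. Let $Y$ consist of the functions whose estimate exceeds $2\tau$. If $|Y|>n/8$, return to step 1.
4. Recursively build $m$-oracles for $f_{Z\cup Y}$ and its conjugate.
5. Regard these as $(m/4)$-oracles for $f_L$ and $f_L^c$. Apply Proposition 9 to $L$ with $R=2$ until scale $M$ is reached.

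*Correctness.* Every $\ell\in L\setminus Y$ satisfies $\ell\le f_S+3\tau\le f_Z+4\tau$ on $I$. Hence $|f_L-f_{Z\cup Y}|\le4\tau$, and the same bound holds for the conjugates. The oracles entering step 5 thus have error at most $5\tau\le(m/4)^{-2}$, as required.

*Probability of a restart.* We use a sample-compression argument [15]. For a nonempty $Z'\subseteq L$, let
$$\operatorname{Viol}(Z')=\{\ell\in L:\max_I(\ell-f_{Z'})>\tau\}.$$
The computed $Z$ satisfies $S\cap\operatorname{Viol}(Z)=\emptyset$ and $Y\subseteq\operatorname{Viol}(Z)$. So a restart implies that the sample misses $\operatorname{Viol}(Z')$ for some $Z'$ with $|Z'|\le n/1000$ and $|\operatorname{Viol}(Z')|>n/8$.

There are at most $(1000e)^{n/1000}\le e^{n/100}$ candidates for $Z'$. The restart probability is therefore at most
$$e^{n/100}(7/8)^{\lfloor n/4\rfloor}\le e^{n/100-n/32+1/8}<\tfrac12 .$$

*Time.* Steps 2 and 3 take $O(n)$ time. Step 5 takes $O(n+M^k)$ time: either $m=M$ and it has two rounds, or $n=O(m^k)$ and its costs are bounded by a geometric series. Both recursive calls involve at most $n/4$ functions, and step 1 runs at most twice in expectation.

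So, for some constant $C$, the expected cost is at most $C(n+M^k)$ plus that of three calls at scale $m$ on lists of size at most $n/4$. Since $m^k\le n$, induction on $n$ bounds it by
$$C(n+M^k)+3(4Cn+Cm^k)\le16Cn+CM^k.\qquad∎$$

One further application of Proposition 8, with $\eta=1$, makes the oracle for $f_L$ return a function of $L$ attaining its reported value. These functions come from a stored sublist of size $O(M^k)$.

## 6. Geometric consequences

### Normalization

Call $K\subset\mathbb R^d$ *normalized* if $r\mathbb B\subseteq K\subseteq\mathbb B$, where $r>0$ is a suitable constant depending only on $d$. We recall a standard way to achieve this by an affine map in $O(n)$ time.

Choose $p_0\in K$. For $i=1,\dots,d$, choose $u_i\ne0$ orthogonal to $p_1-p_0,\dots,p_{i-1}-p_0$, and let $p_i\in K$ maximize $|u_i\cdot(p-p_0)|$. Each choice takes $O(n)$ time, by a scan or by fixed-dimensional linear programming [16].

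In coordinates where $p_0=0$ and $p_i=e_i$, every $y\in K$ satisfies $|y_i|\le1+\sum_{j>i}|y_j|$. So the simplex $\Delta_K=\operatorname{conv}\{p_0,\dots,p_d\}$, with centroid $c$, satisfies
$$\Delta_K\subseteq K\subseteq c+O(1)\,(\Delta_K-c).$$
This gives the normalizing map.

Inclusions of this form are preserved by affine maps and Minkowski sums. Thus, given $\Delta_A$ and $\Delta_B$, we can normalize a sum of affine images of $A$ and $B$ in $O(1)$ time: normalize the corresponding sum of simplices, then rescale. This device follows [1].

A *$\delta$-extreme oracle* answers $\delta$-extreme queries in $O(1)$ time. Such an oracle for $K$ gives one for any nonsingular affine image of $K$. Since $h$ and $w$ are additive, adding the answers for $A$ and $B$ gives one for $A\oplus B$.

### From an oracle to polytopes

Let $K$ be normalized. Identify a facet $\{u_j=\pm1\}$ of $[-1,1]^d$ with $I$. On this facet, each $p\in K$ defines an affine function $u\mapsto u\cdot p$ with slope in $I$. In particular, $h_K$ restricts to a member of $\mathcal F$.

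**Lemma 11.** There is a constant $C$ such that the following holds for all sufficiently small $\delta$. Given a $\delta$-extreme oracle for a normalized body $K$, we can compute in deterministic time $O(\delta^{-k/2})$ polytopes $K^-$ and $K^+$ with
$$(1+C\delta)^{-1}K\subseteq K^-\subseteq K\subseteq K^+\subseteq(1+C\delta)K.$$
Here $K^-$ is the convex hull of $O(\delta^{-k/2})$ oracle answers, and $K^+$ is an intersection of $O(\delta^{-k/2})$ halfspaces.

*Proof.* On the boundary of the cube we have $w_K\le2\sqrt d$. So the oracle gives an $M$-oracle for $h_K$ on each facet, where $M=\lfloor(2\sqrt d\,\delta)^{-1/2}\rfloor$.

Build the $2d$ atlases at scale $M$. Regard the points of their vertex sets as vectors $z$ on the boundary of the cube, and let $p_z$ be the oracle's answer for $z$. Put
$$K^-=\operatorname{conv}\{p_z\},\qquad K^+=\{y:z\cdot y\le z\cdot p_z+M^{-2}\text{ for all }z\}.$$
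Then $K^-\subseteq K\subseteq K^+$. On the boundary of the cube, parts (a) and (b) of Corollary 7 give, respectively,
$$h_{K^+}\le h_K+(4k+1)M^{-2},\qquad h_{K^-}\ge h_K-(4k+1)M^{-2}.$$
Since $h_K\ge r$ there and $M^{-2}=O(\delta)$, the lemma follows. ∎

Below, $\delta$ is a sufficiently small constant multiple of $\varepsilon$. For normalized $K$ we have $h_K\le w_K$, so $(1+O(\delta))K\subseteq K_\varepsilon$.

### Proof of Theorem 3

*Point input.* Normalize $K$. On each facet of the cube, the input points define a list whose envelope is $h_K$. Apply Proposition 10 and the remark after it, with a power of two $M=\Theta(\varepsilon^{-1/2})$ satisfying $M^{-2}\le2r\varepsilon$.

Scale a nonzero query vector so that $|u|_\infty=1$. The structure for its facet returns an input point with error at most $M^{-2}\le\varepsilon w_K(u)$. For $u=0$, return any stored point. All answers come from a stored set of $O(N)$ input points.

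*Halfspace input.* Normalize $K$. Its polar $K^\circ$ is the convex hull of $n$ known points, and $rK^\circ$ is normalized. The point case and Lemma 11 give an intersection $D$ of $O(N)$ halfspaces with $K^\circ\subseteq D\subseteq(1+C\delta)K^\circ$. Then $D^\circ$ is the convex hull of $O(N)$ known points, and
$$(1+C\delta)^{-1}K\subseteq D^\circ\subseteq K.$$
Apply the point case to $D^\circ$. A $\delta$-extreme oracle for $D^\circ$ is a $(C+1)\delta$-extreme oracle for $K$.

*Membership.* Compute $K^+$ by Lemma 11, and build a $\delta$-extreme oracle for $D=(K^+)^\circ$. Since $w_D=O(h_D)$, its answer $p$ for a query point $q$ satisfies
$$(1-O(\delta))h_D(q)\le p\cdot q\le h_D(q).$$
Answer yes exactly when $p\cdot q\le1$. Every $q\in K$ is accepted. Every accepted $q$ lies in $(1+O(\delta))K^+\subseteq K_\varepsilon$. ∎

### Proof of Theorem 2

(a) Build $\delta$-extreme oracles for $A$ and $B$, and add their answers to get one for $K=A\oplus B$. Normalize $K$ and apply Lemma 11. Both $K^+$ and $(1+C\delta)K^-$ lie between $K$ and $K_\varepsilon$. Map the desired one back to the original coordinates.

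(b) We use the reduction of [1, 6]. If the point set $S$ lies in a hyperplane, the normalization procedure finds one, and the width is zero.

Otherwise let $K=\operatorname{conv}S\oplus-\operatorname{conv}S$. Then $h_K=w_S$ and $K_\varepsilon=(1+\varepsilon)K$. The width $\omega$ of $S$ is the radius of the largest origin-centered ball in $K$. Compute $K^+$ as in (a), and choose its halfspace $u\cdot y\le b$ minimizing $b/|u|$. This minimum is the radius of the largest origin-centered ball in $K^+$. Hence
$$w_S(u)/|u|\le b/|u|\le(1+\varepsilon)\omega.$$
One scan of $S$ gives the enclosing slab with normal $u$.

(c) Pass to the affine hull of $S$; dimensions $0$ and $1$ are trivial. The $O(N)$ input points stored by an $(\varepsilon/2)$-extreme oracle form an $\varepsilon$-kernel.

For the diameter, take $K$ as in (b). Lemma 11 gives the affinely invariant inequality $h_{K^-}\ge h_K-C\delta w_K$. In the original coordinates its right side is $(1-2C\delta)h_K$. So the longest of the vectors generating $K^-$ has length at least $(1-2C\delta)\operatorname{diam}S$. That vector is a difference of two known points of $S$. ∎

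### Proof of Theorem 1

For each polytope, store its simplex and a $\delta$-extreme oracle with $\delta=r\varepsilon/16$.

Let $A,B$ be the affine images in the query, and put $K=A\oplus-B$. As observed in [1], $A\cap B\ne\emptyset$ exactly when $0\in K$, and $A_\varepsilon\cap B_\varepsilon\ne\emptyset$ exactly when $0\in K_\varepsilon$. The second statement follows from additivity of support functions.

Normalize $K$ in $O(1)$ time, and let $q$ be the image of the origin. If $|q|>1$, answer no. Otherwise put $\gamma=r\varepsilon$ and
$$\phi(u)=h_K(u)-q\cdot u,\qquad \Gamma=\{u:|u|\le2,\ \phi(u)\le-\gamma/2\}.$$
We have $K\oplus\gamma\mathbb B\subseteq K_\varepsilon$. So if $q\notin K_\varepsilon$, some unit vector $u$ has $\phi(u)\le-\gamma$. Since $\phi$ is $2$-Lipschitz, $\Gamma$ then contains a ball of radius $\gamma/4$.

Run the central-cut ellipsoid method [13], starting from $2\mathbb B$ and maintaining an ellipsoid that contains $\Gamma$. Each cut takes $O(1)$ time and multiplies the volume by at most $e^{-1/(2d+2)}$.

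Let $u$ be the current center. If $|u|>2$, cut with the halfspace $\{v:v\cdot u\le|u|^2\}$. Otherwise ask the oracle for $p\in K$. Its error is at most $\delta w_K(u)\le4\delta=\gamma/4$. There are three cases.

- If $p=q$, answer yes.
- If $u\cdot(p-q)<-\gamma/4$, then $\phi(u)<0$, so $q\notin K$. Answer no.
- Otherwise every $v\in\Gamma$ satisfies $v\cdot(p-q)\le\phi(v)\le-\gamma/2<u\cdot(p-q)$. Cut with $\{v:(v-u)\cdot(p-q)\le0\}$.

After $O(\log\frac1\varepsilon)$ cuts, the ellipsoid has smaller volume than a ball of radius $\gamma/4$. Then $q\in K_\varepsilon$, and we answer yes. ∎

Randomness is used only in Proposition 10. Substituting its deterministic version gives the deterministic bounds stated in Section 1.
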